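\documentclass[12pt]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{geometry}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Lie}[1]{\mathfrak{#1}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\dist}{\varrho}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\Jac}{\operatorname{Jac}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tr}{^{\mathsf{T}}}

\begin{document}

\title[Quasiconformal mappings of rigid Carnot groups]{Quasiconformal mappings of rigid Carnot groups\\ without smoothness assumptions}
\author{Claude}
\date{Autonomous unpublished manuscript}

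\begin{abstract}
We show that a quasiconformal mapping of a rigid Carnot group is smooth, and is affine if it is globally defined, provided that its distortion is small or its Pansu differential is continuous. No proviso is needed for rigid free nilpotent groups, H-type groups and Iwasawa $N$ groups, among others.
\end{abstract}

\maketitle

\section{Introduction}

A Carnot group is called rigid when its contact vector fields form a finite-dimensional space. Such a group has few smooth contact mappings, and one expects it to have equally few quasiconformal mappings. M.~G.~Cowling and A.~Ottazzi \cite{CO} proved that a globally defined quasiconformal mapping of a rigid Carnot group is affine if it is of class $C^2$. However, the quasiconformal mappings that arise in geometry, for instance as boundary values of quasi-isometries, come with horizontal derivatives only, and these are merely measurable. This paper is about removing the smoothness hypothesis.

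The regularity conjecture, formulated by B.~Kleiner, S.~M\"uller and X.~Xie \cite{KMX} following A.~Ottazzi and B.~Warhurst \cite{OW}, states that all quasiconformal mappings between open subsets of a rigid Carnot group are smooth. Two kinds of partial result are known. The first kind applies to all rigid groups, but requires derivatives in all directions. Smoothness was proved for $C^2$ contact mappings in \cite{OW}, and by J.~Lelmi \cite{Lelmi} for those that are $C^1$, or even bi-Lipschitz, in the Euclidean sense. A.~D.~Austin \cite{Austin} treated $C^1$ mappings of the Cartan group, that is, the free nilpotent group of step three with two generators.

The second kind applies to all quasiconformal mappings, but to special groups. The conjecture holds when the strata-preserving automorphisms are similarities, by work of P.~Pansu \cite{Pansu} and of L.~Capogna and Cowling \cite{CC}. It passes to direct products \cite{KMX}, and it holds for the rigid Iwasawa $N$ groups of the real, complex and quaternionic special linear groups \cite{KMXflag}. In these cases the algebra places strong pointwise constraints on the Pansu differential. In a free nilpotent group there are no such constraints.

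We improve the results of both kinds. First, on \emph{every} rigid Carnot group, a quasiconformal mapping is smooth, and affine if globally defined, as soon as its Pansu differential is continuous or its distortion is below a threshold $\lambda_0>1$ that depends only on the group (Theorem \ref{thm:small}). Nothing is assumed about nonhorizontal derivatives. The same theorem reduces the regularity conjecture to the case of global mappings. Second, we prove the conjecture, and show that \emph{all} global quasiconformal mappings are affine, for the rigid members of the three standard families: free nilpotent groups, H-type groups and Iwasawa $N$ groups. For the smooth theory of these, see \cite{Warhurst, Reimann, Yamaguchi}. We also cover the rigid nilradicals of nonmaximal parabolic subgroups of simple Lie groups, and of all parabolic subgroups of split simple Lie groups (Theorem \ref{thm:main}), as well as the groups that meet an algebraic criterion (Theorem \ref{thm:split}). We do not prove the conjecture for every rigid group.

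Our method is to conjugate small left translations by the given mapping, and to study the resulting flows without knowing that they have generators. The rest of this section contains definitions and tools. Section 2 deals with general rigid groups. Sections 3, 4 and 5 treat arbitrary global mappings of several classes of groups, and Section 6 assembles the results.

\subsection{Carnot groups}

Let $G$ be a Carnot group with Lie algebra $\g=\g_{-1}\oplus\dots\oplus\g_{-\ell}$, dimension $n$ and homogeneous dimension $Q$. We identify $G$ with $\g$ by the exponential map, so points may be subtracted. We write $\pi_j$ for the projection onto $\g_{-j}$, and abbreviate $\pi_1x$ to $\bar x$ and $\pi_1\circ f$ to $\bar f$. We denote dilations by $\delta_s$, left translations by $L_g$, a Euclidean norm by $|\cdot|$, the Carnot--Carath\'eodory distance by $\dist$, and its balls by $B(p,r)$. Elements of $\g$ act on functions as left-invariant vector fields. Any two points $x$ and $y$ are joined by a bounded number of horizontal segments $t\mapsto p\exp(tX)$ of total length at most $C\dist(x,y)$. The letter $\Omega$ stands for a connected open subset of $G$.

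Let $\A$ be the group of strata-preserving automorphisms. For $A\in\A$, we write $\|A\|$ for its norm on $\g_{-1}$ and $\Jac A$ for its determinant on $\g$. A map is \emph{affine} if it is of the form $L_g\circ A$, where $A \in \A$.

A vector field whose components in a left-invariant frame form the function $v:\Omega\to\g$ is a \emph{contact field} if
\begin{equation}\label{eq:contact}
Xv+[X,v]\in\g_{-1}\qquad\forall X\in\g_{-1}.
\end{equation}
The group $G$ is \emph{rigid} if the smooth contact fields on each $\Omega$ form a finite-dimensional space. In this case $\ell\geq2$, contact fields are polynomial, their homogeneous components are contact fields, and those of degree $0$ are the strata-preserving derivations \cite{Tanaka, Yamaguchi}. Continuous weak solutions of \eqref{eq:contact} are then polynomial too, as averaging their left translates approximates them by smooth solutions (see \cite{Lelmi}).

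The next lemma is a variant of the finite type criteria of \cite{DR, OW}.

\begin{lemma}\label{lem:finite}
Let $E$ be a finite-dimensional real vector space, and $\mathcal P$ be a subset of $\g_{-1}\times E$. Suppose that for all nonzero linear maps $\xi:\g_{-1}\to\C$ and $Z:E\to\C$, there exists $(X,\zeta)\in\mathcal P$ such that $\xi(X)Z(\zeta)\neq0$. If the distributions $w_\zeta$ on $G$ depend linearly on $\zeta\in E$, and $X^kw_\zeta=0$ for a fixed $k$ and all $(X,\zeta)\in\mathcal P$, then they are polynomials.
\end{lemma}

\begin{proof}
Let $\mathcal U$ be the complex enveloping algebra of $\g$, graded by the dilations, and let $M$ be the quotient of $\mathcal U\otimes E$ by the submodule generated by all $X^k\otimes\zeta$, where $(X,\zeta) \in \mathcal P$. It suffices to show that $\dim M<\infty$, for then all left-invariant derivatives of $w_\zeta$ of high degree vanish. By hypothesis, the module $M/[\g,\g]M$ over the symmetric algebra of $\g_{-1}$ is supported at the origin, so it is finite-dimensional.

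We show by induction on $\dim\g$ that every finitely generated graded module $M$ with this property is finite-dimensional. This is trivial if $\ell=1$. Otherwise, take $T\in\g_{-\ell}\setminus\{0\}$. By induction, $M/TM$ is finite-dimensional, so $M$, being graded, is finitely generated over $\C[T]$. On the finite-dimensional $\g$-module $M/(T-1)M$, the element $T$ acts as the identity, and has trace $0$ as it is a sum of commutators. Hence this module vanishes, and $M$ has rank $0$ over $\C[T]$.
\end{proof}

\subsection{Quasiconformal maps}

A homeomorphism $f$ of $\Omega$ onto an open subset of $G$ is \emph{$\lambda$-quasiconformal} if
\[
\limsup_{s\to0+}\frac{\sup\{\dist(f(x),f(p)):\dist(x,p)=s\}}{\inf\{\dist(f(x),f(p)):\dist(x,p)=s\}}\leq\lambda\qquad\forall p\in\Omega,
\]
and is \emph{global} if $\Omega=G$. We use the following standard facts.

\begin{enumerate}[(Q1)]
\item A quasiconformal map $f$ lies in the horizontal Sobolev space $W^{1,p}_{\loc}$ for some $p>Q$. It is locally H\"older continuous, preserves null sets, and has a Pansu differential $Df\in\A$ almost everywhere. Inverses and compositions are quasiconformal, and the chain rule and change of variables formula hold \cite{Pansu, HK, HKST}.
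\item Let $K(f)$ be the essential supremum of $\|Df\|\,\|(Df)^{-1}\|$, which is at most $\lambda$. If $f$ is defined on $B(p,Cr)$, then it is $\eta$-quasisymmetric on $B(p,r)$, where $C$ and $\eta$ depend only on $G$ and a bound for $K(f)$ \cite{HK, HKST}. So global maps are quasisymmetric and surjective. Further, if $f_k$ is defined on $B(e,k)$ and $K(f_k)$ is bounded, then after composition with translations and dilations, a subsequence converges locally uniformly to a global quasiconformal map.
\item If $K(f)=1$, then $f$ is smooth \cite{CC, CCLO}.
\item The map $f$ takes almost every horizontal line in a given direction to an absolutely continuous horizontal curve. Thus the horizontal derivatives of $\pi_j\circ f$ are polynomials in the lower components of $f$ and the horizontal derivatives of $\bar f$. In particular, $f$ is smooth if $\bar f$ is, and is affine if $Df$ is constant.
\end{enumerate}

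For $g\in G$, we write $f^g$ for $f\circ L_g\circ f^{-1}$, wherever this is defined. We say that a continuous map $\phi:G\to G$ is \emph{sublinear} if $\dist(\phi(y),y)=o(\dist(y,e))$ as $y\to\infty$, or equivalently, if $\delta_R^{-1}\circ\phi\circ\delta_R\to\id$ locally uniformly as $R\to\infty$. Part (iii) of the next lemma is due to Cowling and Ottazzi \cite{CO}; we include a short proof.

\begin{lemma}\label{lem:global}
Let $f$ be a global quasiconformal map.
\begin{enumerate}[(i)]
\item The maps $f^g$ are sublinear, uniformly for $g$ in compact sets.
\item If every $f^g$ is a left translation, then $f$ is affine.
\item If $G$ is rigid and $f$ is a smooth diffeomorphism, then $f$ is affine.
\end{enumerate}
\end{lemma}

\begin{proof}
The maps $L_g$ are sublinear, uniformly for $g$ in compact sets, so (i) follows from quasisymmetry. In (ii), $f(gx)=T(g)f(x)$ for a continuous automorphism $T$. Hence $f$ is a translate of an automorphism, which preserves $\g_{-1}$ by (Q4).

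For (iii), take $V\in\g$. The flow $f^{\exp(tV)}$ is generated by a contact field $W$, and $(\delta_R^{-1})_*W=\sum_{j\leq d}R^jW^j$, where $W^j$ is homogeneous of degree $j$. The field $\sum_j R^{j-d}W^j$ tends to $W^d$ as $R\to\infty$, and generates the flow $\delta_R^{-1}\circ f^{\exp(tR^{-d}V)}\circ\delta_R$. If $d\geq0$, then this flow tends to the identity by (i), and so $W^d=0$. Thus only negative degrees occur, and $\bar W$ is constant. It follows that each $f^{\exp(tV)}$ is a left translation, and (ii) applies.
\end{proof}

\subsection{Differential forms}

A left-invariant form $\omega$ has weight $a$ if $\delta_s^*\omega=s^a\omega$. A general form has \emph{weight at least $a$} if it is a combination, with variable coefficients, of left-invariant forms of weights at least $a$. The Pansu pullback $F_P^*\omega$ is defined like the usual pullback, with $DF$ in place of the differential. We need the approximation theorem of Kleiner, M\"uller and Xie, which we state in components.

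\begin{theorem}[\cite{KMX}]\label{thm:KMX}
Let $F:G\to G'$ be a map of Carnot groups of class $W^{1,p}_{\loc}$, where $p>Q$. There are smooth maps $F_k$, defined on sets that exhaust $G$ and converging locally uniformly to $F$, with the following property. If $\omega$ is a smooth $j$-form on $G'$ of weight at least $a$, and $Y_i\in\g_{-a_i}$, where $a_1+\dots+a_j\leq a$, then
\[
F_k^*\omega(Y_1,\dots,Y_j)\to F_P^*\omega(Y_1,\dots,Y_j)\quad\text{in }L^1_{\loc}.
\]
\end{theorem}

Note that the limit is $0$ if $a_1+\dots+a_j<a$.

\section{Maps of small distortion}

This section is devoted to the following result.

\begin{theorem}\label{thm:small}
Let $G$ be a rigid Carnot group. There exists $\lambda_0>1$ such that a quasiconformal map $f:\Omega\to G$ is a smooth diffeomorphism onto its image, and is affine if $\Omega=G$, in each of the following cases:
\begin{enumerate}[(i)]
\item $K(f)\leq\lambda_0$;
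\item the field of quadratic forms $X\mapsto|Df\,X|^2/\|Df\|^2$ on $\g_{-1}$ agrees almost everywhere with a continuous field;
\item $Df$ agrees almost everywhere with a continuous function;
\item all global quasiconformal maps of $G$ are affine.
\end{enumerate}
\end{theorem}

\begin{proof}[Outline of proof]
We show that if a map is nearly affine at all scales, then its distance from the identity in a H\"older norm is controlled by its uniform distance from the identity. This is a blow-up argument in the spirit of Reshetnyak's stability theory \cite{Resh2} and of \cite{Simon}. We then apply the estimate repeatedly to the flows $f^{\exp(tV)}$, gaining regularity in $t$ each time.
\end{proof}

For a continuous map $h$ from a ball $B$ of radius $r$ to $G$, define
\[
\beta(h,B)=\inf\Bigl\{r^{-1}\sup_{x\in B}|A\bar h(x)-\bar x-c|:A\in\A,\ c\in\g_{-1}\Bigr\}.
\]
This quantity is unchanged when $h$ is composed on the left with an affine map, and when $h$ and $B$ are transformed by a translation or a dilation of the domain.

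\begin{lemma}\label{lem:chain}
There are constants $b_0, C > 0$ with the following property. Suppose that $R\geq1$ and $0<b\leq b_0$, that $\beta(h,B)\leq b$ for all balls $B\subseteq B(e,4R)$, and that $u(x)=\bar h(x)-\bar x$ satisfies $|u|\leq2b$ on $B(e,1)$. Then
\[
|u(x)-u(y)|\leq CbR^{1/2}\dist(x,y)^{3/4}\qquad\forall x,y\in B(e,R).
\]
\end{lemma}

\begin{proof}
For each ball $B$, of radius $r$ say, choose $A_B$ and $c_B$ such that $|A_B\bar h(x)-\bar x-c_B|\leq2br$ on $B$; take $A_B=I$ when $B=B(e,1)$. Suppose that $B'\subseteq B$ and that the ratio of the radii is at most $4$, and put $M=A_BA_{B'}^{-1}$. Comparing increments along horizontal radii of $B'$, we find that $\|M-I\|\leq Cb(1+\|M\|)$. So $\|M^{\pm1}-I\|\leq Cb$ if $b_0$ is small.

Now let $r=\dist(x,y)$ and $B=B(x,r)$. We may pass from $B$ up to $B(e,3R)$ and down to $B(e,1)$ in $k$ such steps, where $k\leq C\log(4R^2/r)$. Hence $\|A_B^{-1}-I\|\leq Cbke^{Cbk}$. Since $\bar h(x)-\bar h(y)=A_B^{-1}(\bar x-\bar y+O(br))$,
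\[
|u(x)-u(y)|\leq Cb(1+k)e^{Cbk}r\leq Cb(R^2/r)^{1/4}r
\]
if $b_0$ is small enough.
\end{proof}

H\"older spaces on $G$ refer to $\dist$ in the domain and $|\cdot|$ in the range.

\begin{lemma}\label{lem:young}
Suppose that $h_k:\Omega\to G$ is quasiconformal, $0<b_k\leq1$, and $U_k=(h_k-\id)/b_k$. If $(U_k)$ is bounded at one point and $(\bar U_k)$ is bounded in $C^{3/4}_{\loc}$, then $(U_k)$ is bounded in $C^{3/4}_{\loc}$. If also $b_k\to0$, then a subsequence converges locally uniformly to a vector field that satisfies \eqref{eq:contact} weakly.
\end{lemma}

\begin{proof}
For an absolutely continuous path $\gamma:[0,1]\to\g_{-1}$, let $\mathcal E(\gamma)$ be the endpoint of the horizontal curve from $e$ with velocity $\gamma'$. This is a finite sum of iterated integrals. By Young's inequality for Stieltjes integrals \cite{Young}, $\mathcal E$ extends to a continuous polynomial on $C^{2/3}([0,1],\g_{-1})$.

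Let $\sigma(t)=x\exp(tX)$, where $0\le t\le 1$ and $|X|\leq1$, be a horizontal segment in a compact subset of $\Omega$. Then
\begin{equation}\label{eq:lift}
h_k(x\exp X)=h_k(x)\,\mathcal E(\bar\sigma+b_k\bar U_k\circ\sigma).
\end{equation}
Indeed, this holds for almost all $x$ by (Q4), and both sides are continuous in $x$. The last factor is $X+O(b_k|X|^{3/4})$. So if $|U_k(x)|\leq M$, then
\[
|U_k(x\exp X)-U_k(x)|\leq C_M|X|^{3/4}.
\]
Joining points by segments proves the first assertion.

Now suppose that $b_k\to0$. Along a subsequence, $U_k\to W$ locally uniformly, and then $\bar U_k\circ\sigma\to\bar W\circ\sigma$ in $C^{2/3}$. By \eqref{eq:lift}, $W(x\exp X)$ is the derivative of $(y,\gamma)\mapsto y\,\mathcal E(\gamma)$ at $(x,\bar\sigma)$ in the direction $(W(x),\bar W\circ\sigma)$. For a smooth direction, this derivative is found by solving the variational equation for horizontal curves, which in a left-invariant frame is $\pi_j(v'+[X,v])=0$ for $j\geq2$. The same holds for $\bar W\circ\sigma$, which is a $C^{2/3}$ limit of smooth paths. Thus $W$ satisfies \eqref{eq:contact} along every horizontal segment.
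\end{proof}

\begin{lemma}\label{lem:apriori}
Let $G$ be rigid. There exist $\epsilon, C>0$ such that, if $h$ is quasiconformal on $B(e,1)$ and $\beta(h,B)\leq\epsilon$ for all balls $B\subseteq B(e,1)$, then
\[
\beta(h,B)\leq C\sup_{x\in B(e,1)}|\bar h(x)-\bar x|\qquad\text{for all balls }B\subseteq B(e,1/2).
\]
\end{lemma}

\begin{proof}
Write $m(h)$ for the supremum in the statement, and put $\rho(p)=1-\dist(p,e)$. Let $M(h)$ be the supremum of $\rho(p)\beta(h,B(p,r))$ over all $p$ and $r$ such that $0<r\leq\rho(p)$. If the lemma fails, then there are maps $h_k$ such that $\beta(h_k,B)\leq1/k$ for all $B$ and $M(h_k)>k\,m(h_k)$. Choose $p_k$ and $r_k$ such that $b_k=\beta(h_k,B(p_k,r_k))$ satisfies $\rho(p_k)b_k\geq M(h_k)/2$. Since $b_k\leq m(h_k)/r_k$, we see that $\rho(p_k)/r_k\to\infty$. Moreover, $\beta(h_k,B)\leq4b_k$ for all balls $B\subseteq B(p_k,\rho(p_k)/2)$.

We compose $h_k\circ L_{p_k}\circ\delta_{r_k}$ with an affine map to obtain a map $g_k$ such that $g_k(e)\in\g_{-1}$ and $|\bar g_k(x)-\bar x|\leq2b_k$ on $B(e,1)$. Then $\beta(g_k,B(e,1))=b_k$, and $\beta(g_k,B)\leq4b_k$ for all $B\subseteq B(e,R_k)$, where $R_k\to\infty$. By Lemmas \ref{lem:chain} and \ref{lem:young}, a subsequence of $(g_k-\id)/b_k$ converges locally uniformly to a contact field $W$ on $G$, and $|\bar W|\leq CR^{5/4}$ on $B(e,R)$ when $R\geq1$.

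As $G$ is rigid, $W$ is polynomial. The growth bound gives $\bar W(x)=c+D\bar x$, where $D$, the component of $W$ of degree $0$, is a strata-preserving derivation. Hence
\[
e^{-b_kD}\bar g_k(x)-\bar x-b_kc=o(b_k)
\]
uniformly on $B(e,1)$. This contradicts the equality $\beta(g_k,B(e,1))=b_k$.
\end{proof}

\begin{lemma}\label{lem:bootstrap}
Let $G$ be rigid, $\epsilon$ be as above, and $f:\Omega\to G$ be quasiconformal. Suppose that each point of $f(\Omega)$ has a neighbourhood $O$ such that $\beta(f^g,B)\leq\epsilon$ for all balls $B\subseteq O$ and all $g$ near $e$. Then $f$ is smooth.
\end{lemma}

\begin{proof}
Fix $V\in\g$, and put $\phi_t=f^{\exp(tV)}$ and $u_t=\phi_t-\id$ for small $t>0$. All the estimates below are locally uniform in $O$. Since $f$ is H\"older continuous, $\dist(\phi_t(y),y)=O(t^\kappa)$ for some irrational $\kappa\in(0,1)$, and so $u_t=O(t^\kappa)$.

Suppose that $u_t=O(t^s)$, where $0<s\leq1$. By Lemmas \ref{lem:apriori} and \ref{lem:chain}, applied after rescaling, $\bar u_t/t^s$ is bounded in $C^{3/4}_{\loc}$. By Lemma \ref{lem:young}, so is $u_t/t^s$. Since $\phi_{2t}=\phi_t\circ\phi_t$,
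\[
u_{2t}-2u_t=u_t\circ\phi_t-u_t=O(t^{s'}),\qquad\text{where }s'=s+3\kappa/4.
\]
Now
\[
u_t=2^{-k}u_{2^kt}-\sum_{j=0}^{k-1}2^{-j-1}(u_{2^{j+1}t}-2u_{2^jt}).
\]
Taking $2^kt$ comparable to a small constant, we deduce that $u_t=O(t^{\min(s',1)})$, provided that $s'\neq1$. Starting from $s=\kappa$, we reach $s=1$ in finitely many steps.

By Lemma \ref{lem:young}, $u_t/t$ now converges along a sequence $t\to0$ to a contact field $W$, which is polynomial. So the distributional derivative of $f$ along the right-invariant vector field determined by $V$ is $W\circ f$. As $V$ is arbitrary, $f$ is $C^1$, and then smooth by induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:small}]
We claim that there exist $\lambda_0>1$ and $R$ such that $\beta(h,B(e,1))\leq\epsilon$ whenever $h$ is quasiconformal on $B(e,R)$ and $K(h)\leq\lambda_0^2$. If not, then by (Q2) there are counterexamples $h_k$ that converge to a global quasiconformal map $h$, while $K(h_k)\to1$. Then $\|Dh_k\|^Q/|\Jac Dh_k|\to1$ uniformly. For every ball $B$, lower semicontinuity gives
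\[
\int_B\|Dh\|^Q\leq\liminf_k\int_B\|Dh_k\|^Q=\liminf_k\vol(h_k(B))\leq\int_B|\Jac Dh|.
\]
So $\|Dh\|^Q\leq|\Jac Dh|$ almost everywhere. Each $A\in\A$ maps $B(e,1)$ into $B(e,\|A\|)$, and comparison of volumes shows that $K(h)=1$. By (Q3) and Lemma \ref{lem:global}, $h$ is affine. Thus $\beta(h_k,B(e,1))\to0$, a contradiction.

Since $K(f^g)\leq K(f)^2$, case (i) follows from the claim and Lemma \ref{lem:bootstrap}, applied to $f$ and $f^{-1}$. In case (iv) the limit $h$ is always affine, so the claim holds for every $\lambda_0$, with $R$ depending on $\lambda_0$, and we conclude in the same way. In case (ii), each point has a neighbourhood on which $K(f\circ A^{-1})\leq\lambda_0$, where $A$ is a nearby value of $Df$, so (i) applies.

In case (iii), let $\Omega'$ be a component of the set where $Df\neq0$. By (ii), $f$ is a diffeomorphism on $\Omega'$. Take $Z\in\g_{-\ell}\setminus\{0\}$. Then $(f^{-1})_*Z$ is a contact field on $\Omega'$, so its $\g_{-\ell}$ component $(Df)^{-1}Z$ is a polynomial. Hence $Df$ cannot tend to $0$ at a point of $\Omega\cap\partial\Omega'$, and $\Omega'=\Omega$.

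Finally, if $\Omega=G$, then Lemma \ref{lem:global} shows that $f$ is affine.
\end{proof}

We say that a rigid Carnot group is \emph{regular} if all its global quasiconformal maps are affine. By Theorem \ref{thm:small}, this is equivalent to the regularity conjecture for the group. By Lemma \ref{lem:global}, it suffices to check that all global quasiconformal maps are smooth.

\section{Carnot groups with diagonalisable derivations}

In this section, we obtain linear differential equations for the Pansu differential of an arbitrary quasiconformal map.

Let $D$ be a strata-preserving derivation that is diagonalisable over $\R$. Write $\g=\g^+\oplus\g^0\oplus\g^-$ according to the signs of the eigenvalues, and let $\Lie k$ be the subalgebra generated by $\g^0\cap\g_{-1}$. We say that a pair $(X,\zeta)$ of nonzero elements of $\g_{-1}$ and $\g_{-\ell}^*$ is \emph{admissible} if, for some such $D$, the vector $X$ lies in $\g^0$ and $\zeta$ annihilates $\g_{-\ell}\cap(\g^++\Lie k+\g^-)$. The set of admissible pairs is $\A$-invariant. Let $E$ be the span of all $\zeta$ that occur in admissible pairs.

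\begin{theorem}\label{thm:split}
A rigid Carnot group is regular if the following conditions hold:
\begin{enumerate}[(a)]
\item for all nonzero linear maps $\xi:\g_{-1}\to\C$ and $Z:E\to\C$, there is an admissible pair $(X,\zeta)$ such that $\xi(X)Z(\zeta)\neq0$;
\item if $Y\in\g_{-1}$ and $E$ annihilates $\ad(\g_{-1})^{\ell-1}Y$, then $Y=0$.
\end{enumerate}
\end{theorem}

Given a global quasiconformal map $f$ and $V\in\g$, we define a measurable function $w_V:G\to\g_{-\ell}$ by
\[
w_V(f(x))=Df(x)\,\pi_\ell\Ad(x^{-1})V.
\]
If $f$ were smooth, this would be the last component of the generator of $f^{\exp(tV)}$. At this stage we do not even know that it is locally integrable.

\begin{lemma}\label{lem:lines}
If $(X,\zeta)$ is admissible, then on almost every coset of $\exp(\R X)$, the function $\zeta(w_V)$ agrees almost everywhere with a polynomial of degree at most $\ell$.
\end{lemma}

\begin{proof}
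Consider the subgroups
\[
N=\exp\g^+,\quad P=N\exp(\R X),\quad S=\exp(\g^0+\g^-),\quad S_1=\exp(\Lie k+\g^-),
\]
and let $\Lie m$ be a dilation-invariant complement of $\Lie k$ in $\g^0$. Multiplication $N\times\exp\Lie m\times S_1\to G$ is a polynomial diffeomorphism that commutes with dilations, and $\exp(\Lie m)S_1=S$. Define
\[
\Psi(u\exp(M)s)=\zeta(\pi_\ell M)\qquad\forall u\in N\quad\forall M\in\Lie m\quad\forall s\in S_1.
\]
Then $\Psi$ is a homogeneous polynomial of degree $\ell$ that agrees with $\zeta$ on $\g_{-\ell}$.

For $(y,y')\in G\times G$, let $z=z(y,y')$ be the unique point of $yN\cap y'S$. By homogeneity,
\begin{equation}\label{eq:near}
\dist(y,z)\leq C\dist(y,y').
\end{equation}
Fix a normal subgroup $H$ complementary to $\exp(\R X)$, and write $z=m\exp(\tau X)$, where $m\in H$. Let $c$ be the polynomial $\sigma\mapsto\Psi(\exp(-\sigma X)m^{-1}y')$, whose degree is at most $\ell$. Thus $m$, $c$ and $\tau$ are smooth functions on $G\times G$, with values in $H$, $\R^{\ell+1}$ and $\R$, and
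\begin{equation}\label{eq:value}
c(\tau)=\Psi(z^{-1}y')=\Psi(y^{-1}y').
\end{equation}
Replacing $y$ by $y\exp(aX)$ replaces $z$ by $z\exp(aX)$. Hence $m$ is right-invariant under $P\times S$, and $c$ is right-invariant under $P\times S_1$.

Let $\nu$ be the pullback by $m$ of a volume form on $H$, normalised so that $d\tau\wedge\nu=z^*\vol$. The Lie algebra $\Lie p\oplus\Lie s$ of $P\times S$ has codimension $n-1$. So the closed form $\nu$ is a multiple, by a function, of the wedge product of a basis of the left-invariant $1$-forms that annihilate $\Lie p\oplus\Lie s$. This product has weight $Q-1$. The first layer of $\Lie p\oplus\Lie s$ is tangent to $P\times S_1$. Hence if $F$ is a smooth function of $(m,c)$, then the weight one part of $dF$ annihilates $\Lie p\oplus\Lie s$, and $dF\wedge\nu$ has weight at least $Q+1$.

Fix $t>0$, and put $\phi_t=f^{\exp(tV)}$ and $\Phi(y)=(y,\phi_t(y))$. By \eqref{eq:near}, $z\circ\Phi$ is sublinear, so it is proper and has degree $1$. Let $\mu$ be the locally finite signed measure on $H\times\R^{\ell+1}\times\R$ obtained by pushing $\Phi_P^*(d\tau\wedge\nu)$ forward by $(m,c,\tau)\circ\Phi$. Take test functions $F(m,c)$ and $\chi(\tau)$, and the smooth approximations $\Phi_k$ of Theorem \ref{thm:KMX}. The forms $\Phi_k^*(F\chi\nu)$ vanish near the boundary of a fixed large ball when $k$ is large. By Stokes' theorem and Theorem \ref{thm:KMX},
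\[
0=\lim_k\int\Phi_k^*\bigl(\chi\,dF\wedge\nu+F\chi'\,d\tau\wedge\nu\bigr)=\int F\chi'\,d\mu.
\]
So $\mu=\mu_0\otimes d\tau$ for a measure $\mu_0$ on $H\times\R^{\ell+1}$. The same approximation and the degree formula show that the projection of $\mu$ to $H\times\R$ is Haar measure. By properness, the support of $\mu_0$ therefore projects onto $H$, and the support of $\mu$ lies in the range of $(m,c,\tau)\circ\Phi$.

Together with \eqref{eq:value}, this proves the following statement. For each $m\in H$, there is a polynomial $c_t$ of degree at most $\ell$ such that, for every $\tau\in\R$, some point $y_t$ satisfies
\[
z(y_t,\phi_t(y_t))=m\exp(\tau X)\qquad\text{and}\qquad\Psi(y_t^{-1}\phi_t(y_t))=c_t(\tau).
\]

Suppose that $m\exp(\tau X)=f(x)$, where $Df(x)$ exists and is invertible, and let $t\to0$. Put $r=t^{1/\ell}$, $x_t=f^{-1}(y_t)$ and $x_t'=\exp(tV)x_t$. By \eqref{eq:near} and Lemma \ref{lem:global}(i), $y_t$ stays bounded, and then $y_t\to f(x)$. Further, $\dist(x_t,x_t')=O(r)$. Differentiability at $x$ and \eqref{eq:near} give
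\[
\dist(x_t,x)\leq C\dist(f(x_t),f(x_t'))\leq Cr+o(\dist(x_t,x)),
\]
so $\dist(x_t,x)=O(r)$. Using differentiability again, we find that
\[
\delta_r^{-1}(y_t^{-1}\phi_t(y_t))=Df(x)\,\delta_r^{-1}(t\Ad(x_t^{-1})V)+o(1)\to w_V(f(x)).
\]
Thus for almost all $m$, the polynomials $c_t(\tau)/t$ converge to $\zeta(w_V(m\exp(\tau X)))$ for almost all $\tau$, and the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:split}]
Let $f$ be a global quasiconformal map, and put $h=f^{-1}$, $A=(Df)\circ h$ and $a=\|A\|^\ell$. If $(X,\zeta)$ is admissible, then $|\zeta\circ A|$ is comparable to $a$, because $K(f)$ is finite. By Lemma \ref{lem:lines} with $V\in\g_{-\ell}$, the function $\zeta\circ A$ is polynomial of bounded degree along almost all cosets of $\exp(\R X)$. So for almost all $y$, the inequality $a(y\exp(tX))\geq a(y)/C$ holds on a subset of $[0,1]$ of measure at least $1/2$.

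By (a), these vectors $X$ span $\g_{-1}$. Choose $X_1,\dots,X_k$ among them so that $t\mapsto\exp(t_1X_1)\cdots\exp(t_kX_k)$ is a submersion almost everywhere. This map sends Lebesgue measure on $[0,1]^k$ to an absolutely continuous measure. By iteration, for almost all $y$, the inequality $a\geq a(y)/C^k$ holds on a set within bounded distance of $y$ whose measure is bounded below. As $a$ is finite almost everywhere, it is locally bounded. The same applies to the inverse map, so $Df$ and $Dh$ are both locally bounded.

Now $X^{\ell+1}\zeta(w_V)=0$ in the sense of distributions for all admissible pairs. By Lemma \ref{lem:finite}, $\zeta(w_V)$ is a polynomial for all $\zeta\in E$ and $V\in\g$.

Regard $E$ as a subspace of $\g^*$, and define
\[
E_0=E,\qquad E_{j+1}=E_j+E_j\circ\ad(\g_{-1}),\qquad\mathcal E_j(y)=E_j\circ\Ad(h(y))^{-1}.
\]
We claim that the continuous subbundles $\mathcal E_j$ of $G\times\g^*$ are smooth. The sections $\zeta\circ A\circ\Ad(h)^{-1}$ are polynomial. They span $\mathcal E_0$ almost everywhere with locally uniform bounds, and hence everywhere. Suppose that $\mathcal E_j$ has a smooth local frame $s_i=e_i\circ\Ad(h)^{-1}$. The $E_j$-valued functions $e_i$ are locally Lipschitz, and almost everywhere
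\[
Xs_i=\bigl(Xe_i-e_i\circ\ad(Dh\,X)\bigr)\circ\Ad(h)^{-1}\qquad\forall X\in\g_{-1}.
\]
So the smooth sections $s_i$ and $Xs_i$ span $\mathcal E_{j+1}$ almost everywhere with locally uniform bounds, and hence everywhere. This proves the claim.

Let $G_*$ be the subgroup of $G$ that stabilises every $E_j$. The orbit map from $G/G_*$ to a product of Grassmannians is an injective immersion, so the continuous map $y\mapsto h(y)G_*$ is smooth. If $x\in G_*$ and $\eta\in E\circ\ad(\g_{-1})^{\ell-2}$, then $\eta\circ\ad(\bar x)=\eta\circ\Ad(x)-\eta$ lies in $E_{\ell-2}\cap\g_{-1}^*$, which is trivial. By (b), $\bar x=0$. Therefore $\bar h$ is smooth, and so is $h$.
\end{proof}

\begin{corollary}\label{cor:irreducible}
Let $G$ be rigid. If the identity component $\A^\circ$ acts irreducibly on $\g_{-1}$ and there is an admissible pair, then $G$ is regular.
\end{corollary}

\begin{proof}
Given $\xi$ and $Z$, choose an admissible pair such that $Z(\zeta)\neq0$. The analytic functions $A\mapsto\xi(AX)$ and $A\mapsto Z(\zeta\circ A^{-1})$ on $\A^\circ$ are nonzero, so their product is nonzero, which gives (a). The vectors $Y$ in (b) form a proper invariant subspace of $\g_{-1}$, which must be trivial.
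\end{proof}

\section{Free nilpotent groups with two generators}

A Carnot group with two generators has no admissible pairs, and here we argue differently.

\begin{theorem}\label{thm:two}
The free nilpotent group of step $\ell$ with two generators is regular whenever $\ell\geq3$.
\end{theorem}

These groups are rigid \cite{Warhurst}, and $\A=\mathrm{GL}(2,\R)$.

\subsection{Step at least four}

\begin{proof}[Proof of Theorem \ref{thm:two} when $\ell\geq4$]
Let $\Lie f=\bigoplus_j\Lie f_j$ be the free Lie algebra on $\g_{-1}$, so that $\g=\Lie f/\Lie r$, where $\Lie r=\bigoplus_{j>\ell}\Lie f_j$. Elements of $\Lie f$ act as vector fields through $\g$. Let $W\subset\Lie f_{\ell+1}$ be the span of all $\ad(X)^\ell Y$, where $X,Y\in\g_{-1}$, and let $\Lie i$ be the ideal that it generates. Take a linear functional $\zeta$ on $\Lie f_{\ell+1}$ that annihilates $W$, and extend it by zero to the other layers. The formula $\omega(a,b)=\zeta([a,b]_{\Lie f})$, for $a$ and $b$ of degree at most $\ell$, defines a closed left-invariant $2$-form on $G$ of weight $\ell+1$. Write $\omega=d\alpha$.

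Let $f$ be a global quasiconformal map, with approximations $f_k$ as in Theorem \ref{thm:KMX}. Since $\Lie f$ is free, there is a linear map $c_k$ from $\Lie f$ to smooth functions such that $c_k(X)=f_k^*\alpha(X)$ for $X\in\g_{-1}$ and $c_k([a,b])=a\,c_k(b)-b\,c_k(a)$. Put $e_k(a)=c_k(a)-f_k^*\alpha(a)$. Then $e_k$ vanishes on $\g_{-1}$, and
\[
e_k([a,b])=a\,e_k(b)-b\,e_k(a)+f_k^*\omega(a,b)\qquad\forall a,b\in\Lie f.
\]
By Theorem \ref{thm:KMX} and induction on the degree, $e_k(a)\to0$ in the sense of distributions if $a$ has degree at most $\ell$, and $e_k(r)\to\zeta(Df\,r)$ if $r\in\Lie f_{\ell+1}$.

If $r\in\Lie r$ and $X\in\g_{-1}$, then $e_k([X,r])=Xe_k(r)$. As $W$ is $\A$-invariant, it follows that $e_k\to0$ on $\Lie i$. By Leibniz' rule, $\ad(X)^jr\in\Lie i$ when $r\in\Lie f_{\ell+1}$ and $j=\ell(\ell+1)$. Hence
\[
X^j\zeta(Df\,r)=\lim_ke_k(\ad(X)^jr)=0\qquad\forall X\in\g_{-1}.
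\]
By Lemma \ref{lem:finite}, $\rho(Df)$ is polynomial, where $\rho$ is the representation of $\A$ on $\Lie f_{\ell+1}/W$.

The module $W$ is the product of a symmetric power of $\R^2$ and the determinant, so its weights have multiplicity one. The weight $(\ell-1,2)$ has multiplicity $\lfloor\ell/2\rfloor\geq2$ in $\Lie f_{\ell+1}$. Thus $\rho$ is nontrivial on $\mathrm{SL}(2,\R)$, and its kernel lies in $\{\pm I\}$. Since $\|\rho(Df)\|$ is comparable to $\|Df\|^{\ell+1}$, the differential of $f$ is locally bounded, as is that of $f^{-1}$. So $Df$ locally takes values in a compact subset of $\A$, and is continuous modulo sign. Theorem \ref{thm:small}(ii) now shows that $f$ is affine.
\end{proof}

\subsection{The Cartan group}

When $\ell=3$, the representation $\rho$ above is zero, and we use degree theory instead. We show that the maps $f^g$ preserve a field of cones. The last part of the argument is reminiscent of the Alexandrov--Zeeman theorem on causal automorphisms \cite{Zeeman}.

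Let $X,Y$ be a basis of $\g_{-1}$. Put $T=[X,Y]$, and $\hat c=[c,T]$ for $c\in\g_{-1}$. Each $u\in G$ may be written as $a+bT+\hat c$, where $a,c\in\g_{-1}$ and $b\in\R$, and we define $q(u)=\det(c,a)$. An element $A$ of $\mathrm{GL}(2,\R)$ acts by
\[
(a,b,c)\mapsto\bigl(Aa,\ (\det A)b,\ (\det A)Ac\bigr).
\]
So $\Jac A=(\det A)^5$, and the $\A$-orbits in $\{q>0\}$ are the level sets of $b^2/q$.

Let $\Gamma$ be the group generated by all $f^g$, where $f$ is a global quasiconformal map and $g\in G$. It contains the left translations and is normalised by $\A$. Each $\phi\in\Gamma$ is sublinear and is joined to the identity by a continuous path in $\Gamma$. In particular, $\phi$ preserves orientation, so $\det D\phi>0$ almost everywhere.

Let $\mathcal V$ be the set of vectors $V=v_1Y+v_2T+v_3\hat X$ such that $v_1>0$ and $v_2^2<2v_1v_3$. For these vectors, and also for $V=\hat X$, the coefficient of $\hat X$ in
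\begin{equation}\label{eq:positive}
\Ad(\exp(-\tau X))V=v_1Y+(v_2-v_1\tau)T+(v_3-v_2\tau+\tfrac12v_1\tau^2)\hat X
\end{equation}
is positive for all $\tau\in\R$. Since $[Y,T]=\hat Y$, the map $(V,V',\tau)\mapsto\exp V\exp V'\exp(\tau X)$ from $\mathcal V\times\mathcal V\times\R$ to $G$ is a submersion at the point where $V=V'=(Y+\hat X)/2$ and $\tau=0$. Its range therefore contains a connected open neighbourhood $O$ of $Y+\hat X$ on which $q>0$.

\begin{lemma}\label{lem:sign}
If $\phi\in\Gamma$ and $x^{-1}x'\in O$, then $q(\phi(x)^{-1}\phi(x'))>0$.
\end{lemma}

\begin{proof}
As $\phi$ is joined to the identity, it suffices to exclude the value $0$. Suppose that $s=\phi(x)^{-1}\phi(x')$ and $q(s)=0$. Then $s$ lies in the subgroup $S$ spanned by $v$, $T$ and $\hat v$, for some $v\in\g_{-1}\setminus\{0\}$. Choose a nonzero $\xi\in\g_{-1}^*$ such that $\xi(v)=0$.

By moving $\phi(x)$ slightly while keeping $s$ fixed, we may suppose that $\phi$ has invertible Pansu differentials $A$ and $A'$ at $x$ and $x'$. Since $O$ is open, we may then rotate the basis $X,Y$ slightly so that $\xi(X)$, $\xi(AX)$ and $\xi(A'X)$ are all nonzero, and still $x^{-1}x'=\exp V\exp V'\exp(\tau_0X)$, where $V,V'\in\mathcal V$.

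Let $\Pi:G\to G/S$ be the projection, and put $\hat\xi(\hat c)=\xi(c)$. The left-invariant form $\omega=\xi\wedge\hat\xi$ has weight $4$, and is the pullback of an invariant area form $\omega_0$ that orients the plane $G/S$. Left translations and dilations preserve this orientation. The key observation is that
\begin{equation}\label{eq:square}
\omega(BX,B\hat X)=(\det B)\,\xi(BX)^2\qquad\forall B\in\A.
\end{equation}
In particular, if $\det B>0$ and $\xi(BX)\neq0$, then the map $F_B$, given by $F_B(\tau,\sigma)=\Pi(B\exp(\tau X+\sigma\hat X))$, is an orientation-preserving diffeomorphism of $\R^2$ onto $G/S$.

Let $\gamma$ be the curve such that $\gamma(0)=e$ and $\gamma^{-1}\gamma'$ is equal to $V$ on $(-1,1)$, to $V'$ on $(1,3)$, and to $\hat X$ elsewhere. Define
\[
\Sigma(\tau,\sigma)=\gamma(\sigma)\exp(\tau X)\qquad\text{and}\qquad F(\tau,\sigma)=\Pi\bigl(\phi(x\Sigma(\tau,\sigma))\bigr).
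\]
Then $F$ takes the same value $p$ at $(0,0)$ and $(\tau_0,2)$. We rescale the domain by $(\tau,\sigma)\mapsto(r\tau,r^3\sigma)$ about one of these points, and the range by a left translation and $\delta_r^{-1}$. As $r\to0$, Pansu differentiability and \eqref{eq:positive} show that the rescaled maps converge locally uniformly to $F_A$ or $F_{A'}$, up to a positive factor in $\sigma$. As $r\to\infty$, they converge to $F_I$, because $\phi$ is sublinear and $\gamma(\sigma)\exp(-\sigma\hat X)$ is bounded. Thus $F$ has degree $1$ over $p$ on a small rectangle about each of the two points, and also on a large rectangle. So it has degree $-1$ on the region $\Delta$ obtained by deleting the small rectangles from the large one.

Take a smooth function $\chi\geq0$ on $G/S$, supported very near $p$, such that $\int\chi\omega_0=1$, and approximations $\phi_k$ as in Theorem \ref{thm:KMX}. For all $y$ near $x$ and all large $k$, the stability of the degree gives
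\[
-1=\int_\Delta\bigl(\phi_k^*\Pi^*(\chi\omega_0)\bigr)_{y\Sigma}(X,\Sigma^{-1}\partial_\sigma\Sigma)\,d\tau\,d\sigma.
\]
We average over $y$ and let $k\to\infty$. By Theorem \ref{thm:KMX}, we may replace $\phi_k^*$ by $\phi_P^*$. The integrand is then nonnegative by \eqref{eq:positive} and \eqref{eq:square}, which is absurd.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:two} when $\ell=3$]
Let $\mathcal C$ be the set of all $\phi(x)^{-1}\phi(xAu)$, where $\phi\in\Gamma$, $x\in G$, $A\in\A$ and $u\in O$. It is open and $\A$-invariant, and it lies in $\{q>0\}$ by Lemma \ref{lem:sign}. Each of its points is joined within $\mathcal C$ to a point where $b=0$. Hence $\mathcal C=\{\Theta>0\}$, where $\Theta=q-\mu b^2$ for some $\mu\geq0$. By construction, $\Gamma$ preserves the set of pairs $(x,x')$ such that $\Theta(x^{-1}x')>0$. So it also preserves the boundary of this set, which is where $\Theta(x^{-1}x')=0$.

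Let $A$ be the Pansu differential of $\phi\in\Gamma$ at some point. After translations, this point is $e$ and $\phi(e)=e$. When $\Theta(u)=0$, define $\xi_u\in\g_{-1}^*$ by
\[
\xi_u(v)=\frac{d}{dt}\Theta(\exp(-tv)u)\Big|_{t=0}.
\]
If $\xi_u(v)>0$, then $\Theta(\phi(\exp(tv))^{-1}\phi(u))>0$ for small $t>0$, and so $\xi_{\phi(u)}(Av)\geq0$. We replace $u$ by $\delta_Ru$ and let $R\to\infty$. Since $\Theta$ is homogeneous and $\phi$ is sublinear, we obtain $\xi_u(Av)\geq0$.

Some $\xi_u$ is nonzero, for otherwise the smooth part of the hypersurface $\{\Theta=0\}$ would be tangent to a bracket-generating family of vector fields. By $\A$-invariance, every nonzero covector is of the form $\xi_u$. Thus $A$ maps each closed half-plane into itself, and is a dilation. So $K(\phi)=1$, and $\phi$ is affine by Theorem \ref{thm:small}. Being sublinear, $\phi$ is a left translation. Lemma \ref{lem:global}(ii) completes the proof.
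\end{proof}

\section{H-type groups and groups with two invariant subspaces}

Here we treat two classes of groups in which the Pansu differential is constrained pointwise.

A step two group is of \emph{H-type} if, for suitable inner products, the maps $J_z$ on $\g_{-1}$ defined by $\langle J_zX,Y\rangle=\langle z,[X,Y]\rangle$ satisfy $J_z^2=-|z|^2I$ for all $z\in\g_{-2}$. The automorphisms of these groups need not be similarities \cite{Saal}.

\begin{theorem}\label{thm:H}
Rigid H-type groups are regular.
\end{theorem}

\begin{proof}
The real and complex Heisenberg groups are not rigid, so $\dim\g_{-2}\geq3$. Let $\mathcal J=\{J_z:z\in\g_{-2}\}$. We identify $\A$ with the group of $A\in\mathrm{GL}(\g_{-1})$ such that $A\tr\mathcal JA=\mathcal J$. It contains $\mathcal J\setminus\{0\}$. As $\mathcal J\setminus\{0\}$ is closed under inversion, $\A$ is closed under transposition.

The action of $\A$ on $\g_{-1}$ is irreducible. Indeed, a proper nonzero invariant subspace and its orthogonal complement would contain irreducible Clifford modules $M$ and $M'$. By the classification of Clifford modules, there is an isometry $T:M\to M'$ such that $TJ_z=\pm J_zT$ for all $z$, with a fixed sign. Extend $T$ by zero, and put $D=T\mp T\tr$. Then $D\tr J_z+J_zD=0$, so $D$ generates a subgroup of $\A$ that does not preserve the subspace.

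The set $\mathcal I$ of complex structures $J_zJ_w$, where $z$ and $w$ are orthonormal, is compact and connected. It consists of all $J^{-1}J'$ whose square is $-I$, where $J,J'\in\mathcal J\setminus\{0\}$, so it is normalised by $\A$. Let $\mathcal S$ be the closure of $\A$ in $\operatorname{End}(\g_{-1})$. This is a semigroup closed under transposition and scalar multiplication. For all $T\in\mathcal S$, we have $T\tr\mathcal JT\subseteq\mathcal J$ and $\mathcal IT=T\mathcal I$.

Take a nonzero orthogonal projection $P\in\mathcal S$ of minimal rank, with range $F$. Then $F$ is $\mathcal I$-invariant. Hence $\dim F\geq4$, and all elements of $\mathcal I$ induce the same orientation of $F$. If $A\in\A$ and $T=PAP\neq0$, then the normalised powers of $T\tr T$ converge to an orthogonal projection in $\mathcal S$, which must be $P$. So $T$ is a similarity of $F$, and it preserves orientation because $\mathcal IT=T\mathcal I$.

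Let $f$ be a global quasiconformal map. If $F=\g_{-1}$, then $K(f)=1$ and $f$ is smooth. Otherwise $PJ_zP$ is a singular element of $\mathcal J$, so it vanishes, and $F$ is abelian. For $A,B\in\A$ and almost all $x$, the map
\[
v\mapsto PB\bar f(x\exp(Av))
\]
from $F$ to $F$ is in $W^{1,p}_{\loc}$, where $p>\dim F$, and its differential is almost everywhere a nonnegative multiple of a rotation. By Liouville's theorem in the form due to Reshetnyak \cite{Resh1}, it is constant or a M\"obius map. Being continuous on all of $F$, it is affine. By irreducibility, $X^2\bar f=0$ for all $X\in\A F$, and these vectors span $\g_{-1}$. By Lemma \ref{lem:finite}, $\bar f$ is polynomial, so $f$ is smooth.
\end{proof}

The first step of the next proof adapts the method of \cite{KMX, KMXflag} for excluding oscillation of the differential.

\begin{theorem}\label{thm:pair}
Suppose that $\g_{-1}=W\oplus W'$, where $W$ and $W'$ are nonzero, and that
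\begin{enumerate}[(a)]
\item each element of $\A$ either preserves or exchanges $W$ and $W'$;
\item if some element exchanges them, then each is spanned by abelian planes;
\item $[W,W']\cap([W,W]+[W',W'])=\{0\}$, and no nonzero element of either subspace commutes with all of the other.
\end{enumerate}
Then every global quasiconformal map $f$ is affine.
\end{theorem}

\begin{proof}
Let $E$ be the set where $Df$ preserves $W$. We first show that $E$ or its complement is null, and for this we may suppose that (b) applies. Take independent commuting vectors $X,Y\in W$. The form $\omega=\iota_X\iota_Y\vol$ is closed and has weight $Q-2$. Its Pansu pullback corresponds to the bivector field
\[
T=|\Jac Df|\,(Df)^{-1}X\wedge(Df)^{-1}Y\in L^{Q/(Q-2)}_{\loc}.
\]
By Stokes' theorem and Theorem \ref{thm:KMX}, $\int T(d\chi,\xi)=0$ for all test functions $\chi$ and all $\xi\in\g_{-1}^*$. Considering separately those $\xi$ that annihilate $W'$ and those that annihilate $W$, we see that $\int_ET(d\chi,\xi)=0$.

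Take dual bases $X_j$ and $\xi_j$ of $\g_{-1}$ and $\g_{-1}^*$, replace $(\chi,\xi)$ by $(\chi X_j\psi,\xi_j)$, and sum over $j$. The second derivatives of $\psi$ cancel, as the factors of $T$ commute in $\g$. So $\int_ET(d\chi,d\psi)=0$ for smooth $\psi$. By density this holds for $\chi,\psi\in W^{1,Q}_{\loc}$ when $\chi$ has compact support. We apply it to $\chi\circ f$ and $\xi\circ\bar f$, where $\xi(X)=0$ and $\xi(Y)=1$, and obtain $\int_{f(E)}X\chi=0$. Thus the indicator function of $f(E)$ is annihilated by $W$, and similarly by $W'$, so it is constant.

After composing with an automorphism, we may suppose that $Df$ preserves $W$ and $W'$ almost everywhere. By a theorem of E.~Le Donne and Xie \cite[Theorem 1.1 and Section 4.1]{LX}, $f$ is then bi-Lipschitz, and permutes the left cosets of each of the subgroups $H$ and $H'$ generated by $W$ and $W'$.

Take $Z\in\g_{-\ell}$. The map $\phi=f^{\exp Z}$ moves points a bounded distance and permutes these cosets. So if $u=y^{-1}\phi(y)$, then $uH$ is at finite Hausdorff distance from $H$. The polynomial map $h\mapsto huH$ from $H$ to $G/H$ is therefore bounded, hence constant, and $u$ normalises $H$. Thus $[\bar u,W]\subseteq[W,W]$, and $\bar u\in W$ by (c). Likewise $\bar u\in W'$, so $\bar u=0$. Hence $\phi$ is a left translation, by an element $z(Z)$ that is central since the displacement is bounded. The map $z$ is linear, and takes values in $\g_{-\ell}$ because $\dist(z(tZ),e)\leq C|t|^{1/\ell}$. It follows that $Df=z$ on $\g_{-\ell}$, and that $f$ induces a bi-Lipschitz map of $G/\exp\g_{-\ell}$ that permutes the corresponding cosets.

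We repeat this argument in the successive quotients. In the end, $Df$ is constant on $\g_{-2}$, and $f$ induces a product map $(w,w')\mapsto(f_1(w),f_2(w'))$ of $W\oplus W'$. So $[Df_1(w)X,Df_2(w')Y]$ is essentially independent of $(w,w')$ for all $X\in W$ and $Y\in W'$. By (c), $Df_1$ and $Df_2$ are constant, and $f$ is affine.
\end{proof}

\section{Quasiconformal maps of the standard families}

We now combine the preceding results. The nilradical of a parabolic subgroup carries its usual stratification, and the Iwasawa $N$ groups are the nilradicals of the minimal parabolic subgroups.

\begin{theorem}\label{thm:main}
Let $G$ be a rigid Carnot group of one of the following kinds:
\begin{enumerate}[(i)]
\item a free nilpotent group;
\item an H-type group;
\item the Iwasawa $N$ group of a real simple Lie group;
\item the nilradical of a nonmaximal parabolic subgroup of a real simple Lie group, or of any parabolic subgroup of a split real simple Lie group.
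\end{enumerate}
Then every quasiconformal map between open subsets of $G$ is smooth, and every global quasiconformal map of $G$ is affine.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:small}, we must show that $G$ is regular. Case (ii) is Theorem \ref{thm:H}, and case (i) with two generators is Theorem \ref{thm:two}. If $\g$ is free on $X_1,\dots,X_k$, where $k\geq3$, let $DX_2=(1-\ell)X_2$, $DX_3=0$, and $DX_j=X_j$ otherwise. Then $\Lie k=\R X_3$, while $\ad(X_1)^{\ell-1}X_2\in\g^0$. So there is an admissible pair, and Corollary \ref{cor:irreducible} applies.

Now let $\g$ be the nilradical of a parabolic subalgebra of a real simple Lie algebra $\Lie s$, with Levi factor $\Lie l$. Let $\Sigma$ be the set of simple restricted roots that are not roots of $\Lie l$, and $\theta$ be the highest restricted root. We recall that $\g_{-1}$ is the sum of inequivalent irreducible $\Lie l$-modules $W_\alpha$, where $\alpha\in\Sigma$, and that $\g_{-\ell}$ is irreducible and is the centre of $\g$. For all real numbers $t_\alpha$, there is a derivation that acts on $W_\alpha$ as $t_\alpha$. It acts on $\g_{-\ell}$ as $\sum m_\alpha t_\alpha$, where $m_\alpha>0$ is the coefficient of $\alpha$ in $\theta$.

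Suppose first that $|\Sigma|\geq3$. Given $\alpha\in\Sigma$, we may take $t_\alpha=0$ and the other $t_\gamma$ nonzero so that $\sum m_\gamma t_\gamma=0$. Hence all pairs of nonzero elements of $W_\alpha$ and $\g_{-\ell}^*$ are admissible, and condition (a) of Theorem \ref{thm:split} holds. Condition (b) holds because every nonzero ideal meets the centre.

Suppose next that $|\Sigma|=2$. We verify the hypotheses of Theorem \ref{thm:pair}. The two modules do not commute, as the Dynkin diagram is connected, so (c) follows from irreducibility and the derivations above. By K.~Yamaguchi's theorem \cite[Section 5]{Yamaguchi}, the Tanaka prolongation of $\g$ is either infinite-dimensional or equal to $\Lie s$, and here it must be $\Lie s$. Thus each element of $\A$ extends to a graded automorphism of $\Lie s$, which gives (a). If the two modules are exchanged, then the restricted Dynkin diagram has a nontrivial symmetry, so it is of type $A$, $D$ or $E$. If $W_\alpha$ involves more than one root, then it involves $\alpha+\gamma$ for some simple root $\gamma$, and the root spaces of $\alpha$ and $\alpha+\gamma$ commute. Otherwise $W_\alpha$ is an abelian root space, whose dimension is at least $2$ since $G$ is not the Heisenberg group. In both cases $W_\alpha$ contains an abelian plane, and (b) follows by irreducibility.

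Finally, suppose that $|\Sigma|=1$. Nonabelian Iwasawa $N$ groups of real rank one are of H-type, so we may suppose that $\Lie s$ is split. If its rank is at most $2$, then the only rigid example is the Cartan group, which we have treated. So let the rank be at least $3$. By Corollary \ref{cor:irreducible}, we need just one admissible pair.

Given a root $\alpha$ of $\g_{-1}$, take $D=\ad H$, where $H$ is a generic element of $\ker\alpha\cap\ker\theta$ in the Cartan subalgebra. The roots of $\g^0$ are then the roots of $\g$ in the plane spanned by $\alpha$ and $\theta$. We obtain an admissible pair unless the root space of $\theta$ lies in $\Lie k$. Suppose that it does so for every $\alpha$. Then the roots in each such plane form a system of type $A_2$ or $B_2$ with highest root $\theta$, whose simple roots belong to $\g_{-1}$ or $\Lie l$. Inspection of these systems leaves two possibilities.

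The first is that $\ell=2$ and $\theta-\alpha$ is a root for every $\alpha$. Then $\theta$ is proportional to the sum of the roots of $\g_{-1}$, so it is orthogonal to the roots of $\Lie l$. Hence $\dim\g_{-2}=1$, and $G$ is a Heisenberg group, which is not rigid. The second is that $\ell=3$, there are two root lengths, and every long root of $\g_{-1}$ is orthogonal to $\theta$. Then $\Lie s$ is of type $F_4$, with $\theta=2\alpha_1+3\alpha_2+4\alpha_3+2\alpha_4$ and $\Sigma=\{\alpha_2\}$. But $\alpha_1+\alpha_2$ is long and is not orthogonal to $\theta$. So an admissible pair exists.
\end{proof}

Xie has conjectured that quasiconformal maps of Carnot groups other than Euclidean spaces and real Heisenberg groups are locally bi-Lipschitz, and bi-Lipschitz if they are global. This is known for nonrigid groups (see \cite{KMX}).

\begin{corollary}
Xie's conjecture holds for the groups in Theorems \ref{thm:split} and \ref{thm:main}. For these groups, the global quasiconformal maps, the global bi-Lipschitz maps and the affine maps coincide.
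\end{corollary}

\end{document}
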